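\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\dd}{\mathrm d}
\newcommand{\wh}{\widehat}
\newcommand{\A}{\mathcal A}

\begin{document}

\title{\bf Simplicial volume and analytic integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find topological obstructions to integrability by real analytic first integrals, in any number of degrees of freedom and with no assumption on the singularities of the integrals. We prove that a compact regular energy level of an analytically integrable Hamiltonian has zero simplicial volume. Then we prove that on a closed negatively curved symplectic manifold of dimension at least four, no Hamiltonian with non-resonant equilibria is analytically integrable.
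\end{abstract}

\section{Introduction}

In 1979 Kozlov~\cite{Ko} discovered that topology alone can rule out integrability: the geodesic flow of an analytic metric on a closed surface of genus at least two has no additional analytic first integral. Taimanov~\cite{Ta1,Ta2} extended this to all dimensions, and Liu, Liu and Zhang~\cite{LLZ} recently proved that analytically integrable geodesic flows have zero entropy. These results concern cotangent bundles. On an arbitrary symplectic manifold Fomenko constructed smooth integrable systems, and he raised the problem of whether analytic ones exist~\cite{Fo2}.

Figalli, Palmer and Pelayo~\cite{FPP} treat integrable systems as Hamiltonian $\R^n$-actions. They ask for invariants of systems outside the toric and semitoric classes, and they point to Yau's restrictions~\cite{Yau} on the manifolds which carry actions of compact groups. A basic restriction of this kind is that a closed manifold with a nontrivial circle action has zero simplicial volume~\cite{Gr1,Yano}. In this paper we prove counterparts of this fact for analytic Hamiltonian $\R^n$-actions.

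All symplectic manifolds $(M^{2n},\omega)$ below are connected and real analytic. An \emph{analytic integrable system} is an analytic map $F=(f_1,\dots,f_n)\colon M\to\R^n$ whose components Poisson commute and satisfy $\dd f_1\wedge\dots\wedge\dd f_n\not\equiv0$. A function $H$ is \emph{analytically integrable} if $H=f_1$ for some such $F$. For a closed oriented manifold $M$ and a homomorphism $\vartheta\colon\pi_1(M)\to\Ga$, let $\|M\|_\vartheta$ be the $\ell^1$-seminorm of the image of $[M]$ in $H_*(\Ga;\R)$. When $\vartheta$ is the identity this is the \emph{simplicial volume} $\|M\|$~\cite{Gr1}.

\begin{theorem}[Energy levels]\label{thm_level}
Let $Y$ be a compact connected component of a level set of an analytically integrable Hamiltonian $H$, with $\dd H\neq0$ on $Y$. Then $\|Y\|=0$.
\end{theorem}

The integrals are allowed to be dependent at every point of $Y$. For $n=2$, Theorem~\ref{thm_level} follows from the description of energy levels as graph manifolds~\cite{Fo1,MF}.

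\begin{cor}\label{cor_open}
If $Y$ is a closed oriented $(2n-1)$-manifold with $\|Y\|>0$, then $Y\times\R$ has no proper analytic integrable system, for any analytic symplectic form. Such symplectic manifolds exist for all $n\geq2$.
\end{cor}

Our main result concerns closed phase spaces. Call an equilibrium of $H$ \emph{real} if the eigenvalues $\pm\lambda_1,\dots,\pm\lambda_n$ of the linearized Hamiltonian vector field are all real. A real equilibrium is \emph{resonant} if $\lambda_1,\dots,\lambda_n$ are linearly dependent over $\mathbb Q$, and otherwise we call it a \emph{saddle}.

\begin{theorem}[Closed phase spaces]\label{thm_main}
Let $H$ be an analytically integrable Hamiltonian on a closed symplectic $2n$-manifold $M$, with no real resonant equilibrium. Let $\vartheta\colon\pi_1(M)\to\Ga$ be a homomorphism. Then:
\begin{enumerate}
\item[\textup{(i)}] $H$ has at least $\|M\|_\vartheta\big/\big(8^n(2n)!\big)$ saddles;
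\item[\textup{(ii)}] if $\|M\|_\vartheta>0$, then $\Ga$ contains $n$ pairwise commuting non-amenable subgroups.
\end{enumerate}
\end{theorem}

Both conclusions are modeled on a product of $n$ surfaces of genus at least two, with $H$ a generic linear combination of analytic Morse functions on the factors. Part (ii) says that this product structure is forced on the fundamental group.

\begin{cor}\label{cor_closed}
Let $M$ be a closed symplectic manifold of dimension $2n\geq4$. Suppose that
\begin{enumerate}
\item[\textup{(a)}] $M$ has a map of nonzero degree to a closed oriented manifold of negative curvature, or
\item[\textup{(b)}] $M$ is locally symmetric of noncompact type and is not finitely covered by a product of surfaces.
\end{enumerate}
Then no Hamiltonian on $M$ without real resonant equilibria is analytically integrable.
\end{cor}

This applies to compact quotients of the complex ball, which exist in all dimensions~\cite{Bo}, and to their blow-ups. The only condition on $H$ involves its Hessians at the equilibria. Corollary~\ref{cor_open} answers Fomenko's question negatively for proper systems on open manifolds. For closed manifolds we do not settle it, since systems with real resonant equilibria are not excluded; see Remark~\ref{rem_open}.

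The proofs use several known ideas. Pushing loops into families of Liouville tori is due to Taimanov~\cite{Ta1}. Localizing simplicial volume at the deepest strata of a stratification is due to Gromov~\cite{Gr2}; see also~\cite{AK}. The fans in Section~\ref{sec_saddle} appear in the work of Zung and Minh~\cite{ZM} on $\R^n$-actions on $n$-manifolds, and the tilings built from them recall de Bruijn's~\cite{dB}. The closest result to our product structure is Zung's theorem~\cite{Zu1} that a non-degenerate singular fiber satisfying a non-splitting condition is almost a direct product, which Oshemkov~\cite{Os} expressed through commuting permutations. Our fibers need not satisfy either hypothesis. We show that their contribution to the simplicial volume is nevertheless a sum of contributions of products, indexed by the vertices of a generic hyperplane arrangement.

In Section~\ref{sec_sv} we review the facts needed about simplicial volume. In Section~\ref{sec_actions} we stratify analytic systems and prove Theorem~\ref{thm_level}. Sections~\ref{sec_saddle} and~\ref{sec_local} study the invariant sets which contain the saddles. In Section~\ref{sec_closed} we prove Theorem~\ref{thm_main} and Corollary~\ref{cor_closed}.

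\section{Simplicial volume}\label{sec_sv}

In this section $M$ is a closed oriented $N$-manifold and $\wh M\to M$ is the principal $\Ga$-bundle defined by $\vartheta$. For a space $X$ mapping to $M$ we write $\wh X$ for the pullback. An open set $V\subset M$ is \emph{amenable} if each component of $\wh V$ has amenable stabilizer in $\Ga$. Throughout the paper $\chi\colon\R\to[0,1]$ is a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Let $Z$ be the disjoint union of the sets $\Ga/A$, over all amenable subgroups $A$. It contains $\Ga$, and every $\Ga$-set with amenable stabilizers maps equivariantly to it. Let $\A\supset Z$ be the affine space of finitely supported functions $Z\to\R$ with sum $1$. A map to $\A$ is \emph{smooth} if locally it is a smooth map to a finite-dimensional affine subspace. The next lemma is a form of the duality with bounded cohomology~\cite{Gr1,Fr}.

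\begin{lemma}\label{lem_form}
There is a $\Ga$-invariant $N$-form $\Om$ with constant coefficients on $\A$ such that
\[
|\Om(u_1,\dots,u_N)|\leq N!\prod_j\|u_j\|_1\qquad\text{and}\qquad \int_M\Phi^*\Om=\|M\|_\vartheta
\]
for every smooth equivariant map $\Phi\colon\wh M\to\A$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem there is an invariant cocycle $c\colon\Ga^{N+1}\to[-1,1]$ with value $\|M\|_\vartheta$ on $[M]$. By amenability we can assign equivariantly to each $z\in Z$ a mean on $\Ga$, the Dirac mass when $z\in\Ga$. Applying these means to the variables in a fixed order extends $c$ to an invariant cocycle $Z^{N+1}\to[-1,1]$. Antisymmetrize it, extend it multilinearly, and put $\Om(u_1,\dots,u_N)=N!\,c(t,u_1,\dots,u_N)$. The cocycle identity shows that this is independent of $t\in\A$.

The integral of $\Om$ over an affine simplex is the value of $c$ on its vertices. So the formula holds for an equivariant map which is affine on the simplices of a smooth triangulation and sends vertices to $\Ga$. Any $\Phi$ is joined to this map by a linear homotopy, and Stokes' theorem applies.
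\end{proof}

\begin{lemma}\label{lem_collapse}
Let $M_0\subset\dots\subset M_N=M$ be closed sets such that $M_k\setminus M_{k-1}$ has an amenable neighborhood $V_k$ for $1\leq k\leq N$. Let $d_k\geq0$ be a smooth function with zero set $M_k$, and let $Q\subset M\setminus M_0$ be compact. Then over the interior of $Q$ there is a smooth equivariant map to $\A$ which is locally a smooth function of $(d_1,\dots,d_{N-1})$.
\end{lemma}

\begin{proof}
By compactness we can choose $\eta_1,\dots,\eta_N>0$ successively so that
\[
\{x\in Q\mid d_k\leq2\eta_k,\ \ d_j\geq\eta_j\text{ for }1\leq j<k\}\subset V_k .
\]
The functions $m_k=\chi(d_k/\eta_k)\prod_{1\leq j<k}(1-\chi(d_j/\eta_j))$ have sum $1$, since $d_N=0$. Take $\sum_k m_k\zeta_k$, where $\zeta_k\colon\wh V_k\to Z$ is equivariant and locally constant.
\end{proof}

\section{Analytic Hamiltonian $\R^n$-actions}\label{sec_actions}

Let $F$ be an analytic integrable system with $f_1=H$. We write $\mathcal X_f$ for the Hamiltonian vector field of $f$, and $\varphi^t$ for the flow of $\mathcal X_H$. A \emph{first integral} is a germ of an analytic function which Poisson commutes with all the $f_i$. We use the standard finiteness properties of relatively compact subanalytic sets~\cite{vdDM}.

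\subsection{An invariant stratification}

Here $M$ is either closed, or a small relatively compact collar $\{|H-H(Y)|<\eta\}$ of a hypersurface $Y$ as in Theorem~\ref{thm_level}. A \emph{symmetry} is a locally defined analytic vector field whose flow preserves $F$.

\begin{prop}\label{prop_strat}
There are closed sets $M_0\subset\dots\subset M_{2n}=M$, with $M_0$ finite, such that:
\begin{enumerate}
\item[\textup{(a)}] every $M_k$ is invariant under all symmetries;
\item[\textup{(b)}] $M_k\setminus M_{k-1}$ is a submanifold, and the fundamental group of each of its components has virtually abelian image in $\pi_1(M)$.
\end{enumerate}
In the case of a collar we may also require $Y\subset M_{2n-1}$.
\end{prop}

\begin{proof}
The critical values of $F$ form a subanalytic set with empty interior. Choose a subanalytic triangulation of a cube containing $F(M)$ which is compatible with this set. For a collar make it compatible also with the hyperplanes on which the first coordinate is $H(Y)$ or $H(Y)\pm\eta$. Let $U$ be the preimage of the union of the open $n$-simplices. It is open, dense, subanalytic and invariant under symmetries. By the Liouville--Arnold theorem its components are products of a cell and a torus.

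Put $M_{2n-1}=M\setminus U$. Given $M_k$, obtain $M_{k-1}$ by removing the points near which $M_k$ is a $k$-dimensional analytic submanifold over which all $M_l\setminus M_{l-1}$, $l>k$, satisfy Whitney's condition (b). Then $M_{k-1}$ is closed and subanalytic of dimension less than $k$~\cite{vdDM,Tamm}. The construction commutes with local analytic diffeomorphisms preserving $U$, which gives (a).

The components of the sets $M_k\setminus M_{k-1}$ form a Whitney stratification. By the Thom--Mather theorem~\cite[Part I, \S\S1.4--1.5]{GM}, a stratum $\Sigma$ has a neighborhood $N$ which is a locally trivial stratified bundle over $\Sigma$, with fiber the cone over a compact stratified set. The fiber of $N\cap U\to\Sigma$ has finitely many components, and it is nonempty because $U$ is dense. Hence, for a component $N'$ of $N\cap U$, the image of $\pi_1(N')$ has finite index in $\pi_1(N)=\pi_1(\Sigma)$. Its image in $\pi_1(M)$ is abelian since $N'\subset U$.
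\end{proof}

By (b), a tubular neighborhood of $M_k\setminus M_{k-1}$ is amenable. By (a), all symmetries vanish on $M_0$, so $\dd F=0$ there.

\begin{proof}[Proof of Theorem~\ref{thm_level}]
Apply Proposition~\ref{prop_strat} to a collar of $Y$ on which $\dd H\neq0$. Then $M_0$ is empty. Lemma~\ref{lem_collapse}, applied to the filtration $Y\cap M_k$, $0\leq k\leq2n-1$, gives an equivariant map $\wh Y\to\A$ of rank at most $2n-2$. So $\|Y\|=0$ by Lemma~\ref{lem_form}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_open}]
If $F$ is proper, then $|F|^2$ is proper and analytically integrable. The part of a large regular level of $|F|^2$ lying in $Y\times(0,\infty)$ is homologous to $Y\times\{0\}$. Theorem~\ref{thm_level} then gives $\|Y\|=0$. For examples, multiply the symplectization of a closed hyperbolic $3$-manifold, with an analytic contact form, by $n-2$ surfaces of genus two.
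\end{proof}

\subsection{Equilibria}

We use the following theorem, whose non-resonant case is due to Ito~\cite{It}.

\begin{theorem}[{\cite[Theorem 1.1]{Zu2}}]\label{thm_zung}
Near an equilibrium of an analytically integrable Hamiltonian $H$ there are real analytic symplectic coordinates in which $H$ Poisson commutes with the semisimple part $H_{ss}$ of its quadratic part.
\end{theorem}

\begin{lemma}\label{lem_nf}
Let $p$ be an equilibrium of $H$.
\begin{enumerate}
\item[\textup{(a)}] If $p$ is not real, then in suitable coordinates centered at $p$ there is a nontrivial linear symplectic circle action preserving $F$.
\item[\textup{(b)}] If $p$ is a saddle, there is a polydisc $D_p$ centered at $p$ with coordinates $z_i=(x_i,\xi_i)$ such that $\omega=\sum\dd\xi_i\wedge\dd x_i$ and $F=g_p(q)$. Here $q_i=x_i\xi_i$, the map $g_p$ is analytic, and $H=H(p)+\sum\lambda_iq_i+O(|q|^2)$. At each point of $C_p=\{q=0\}\subset D_p$ the first integrals are exactly the convergent series in $q$.
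\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates of Theorem~\ref{thm_zung}, $\mathcal X_{H_{ss}}$ is the semisimple part of the operator $\mathcal X_H$ on each space of finite jets. So it annihilates $F$. Diagonalizing over $\mathbb C$, we see that $F$ is also annihilated by the part of $\mathcal X_{H_{ss}}$ with imaginary eigenvalues. In case (a) the flow of that part is dense in a nontrivial torus, which contains a circle.

In case (b) we may take $H_{ss}=\sum\lambda_iq_i$, and the monomials commuting with it are those in $q$. The fields $\mathcal X_{f_i}$ and the fields $\mathcal X_{q_i}=x_i\partial_{x_i}-\xi_i\partial_{\xi_i}$ have the same span at generic points. So a first integral at $y\in C_p$ commutes with every $q_i$. If $z_j(y)\neq0$ it depends on $z_j$ only through $q_j$, and expanding in the remaining variables gives the claim.
\end{proof}

From now on $M$ is closed and $H$ has no real resonant equilibrium. There are finitely many saddles, since they are isolated points of the analytic set $\{\dd H=0\}$. We take $D_p$ so small that on each coordinate plane $z_j$ the equation $H=H(p)$ defines the two axes. A \emph{chart} is a set $\varphi^t(D_p)$ with the transported coordinates. The map $F$ has the same expression in it as in $D_p$.

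\begin{lemma}\label{lem_edge}
Let $E$ be the trajectory of $\mathcal X_H$ containing a half-axis of $D_p$. At its other end, $E$ converges to a saddle $p'$ along a half-axis of $D_{p'}$.
\end{lemma}

\begin{proof}
In the Grassmann bundle of $n$-planes in $TM$, let $\mathcal G$ be the closure of the set of planes $\ker\dd F(x)$ at regular points $x$. In a chart these planes are spanned by the $\mathcal X_{q_i}$, so the fiber $\mathcal G_x$ is a product of one circle for each $i$ with $z_i(x)=0$. The set
\[
W=\{x\in M\mid \dim\mathcal G_x\geq n-1,\ H(x)=H(p)\}
\]
is subanalytic and invariant under symmetries, and it meets $D_p$ in the coordinate axes. Let $W'$ be the set of points at which $W$ is a smooth curve and $\mathcal X_H\neq0$. Its components are subanalytic and are trajectories of $\mathcal X_H$. One of them is $E\cong\R$. Hence $E$ has a limit $p'$ at its other end. The flows of the $f_i$ preserve $E$, so $\dd F(p')=0$.

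Suppose that $p'$ is not real, and take $y\in E$ near $p'$. The orbit of $y$ under the circle of Lemma~\ref{lem_nf}(a) lies in $W'$, hence in $E$, so it is a point. Thus the circle acts on a small neighborhood of $y$ contained in a chart. At regular points its generator is tangent to the fibers of $F$ and commutes with the $\mathcal X_{f_i}$. So along each regular orbit it is a constant combination of the $\mathcal X_{f_i}$, and therefore of the $\mathcal X_{q_i}$. Such a combination has no nonconstant closed trajectory in the chart. The circle then acts trivially on an open set, which is a contradiction. Hence $p'$ is a saddle, and $E\subset W$ reaches it along a half-axis.
\end{proof}

\section{Saddle complexes}\label{sec_saddle}

Give the union of all the sets $\varphi^t(C_p)$ the topology in which these sets are open subspaces. This is consistent: the germ of such a set at $y$ is the zero set of the first integrals vanishing at $y$. A \emph{saddle complex} is a connected component $L_0$ of this union. It injects continuously into $M$. We fix one in this section and the next.

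\subsection{A momentum map}

The map $F$ may be very degenerate along $L_0$, so we first replace it. By Lemma~\ref{lem_nf}(b), the first integrals form a locally constant sheaf on $L_0$. Its monodromy group $\Theta$ at a saddle $p$ consists of germs of diffeomorphisms $\theta$ of $(\R^n,0)$ with $g_p\circ\theta=g_p$. This group is finite. Indeed, if $\theta_1,\dots,\theta_m$ are distinct, then for generic small $q$ the points $\theta_l(q)$ are distinct isolated points of one fiber of $g_p$. On a compact cube the number of such points is uniformly bounded.

Let $L\to L_0$ be the covering with group $\Theta$ on which the sheaf is constant. We lift charts and saddles to $L$. The square of the maximal ideal of the stalk has a $\Theta$-invariant complement in that ideal. So the ideal has generators $P=(P_1,\dots,P_n)$ on which $\Theta$ acts by orthogonal matrices. In a chart centered at $p$ we have $P=A_pq+O(|q|^2)$ with $A_p$ invertible. The fields $\mathcal X_{\langle u,P\rangle}$, $u\in\R^n$, generate a local $\R^n$-action $\Psi$ on $L$, which is linear in each chart. Writing $H=H(p)+\langle u_0,P\rangle+O(|P|^2)$, we have $\varphi^t=\Psi_{tu_0}$ on $L$.

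The basis dual to the columns of $A_p$ determines $n$ lines in $\R^n$. Let $\R v_i$, $i\in I$, be all the distinct lines obtained from the saddles of $L$, with $|v_i|=1$. We call the elements of the finite set $I$ \emph{directions}. Let $S(p)\subset I$ be the $n$ directions at $p$, and use them to label the coordinates. Replacing $(x_i,\xi_i)$ by $(\xi_i,-x_i)$ where necessary, we get
\begin{equation}\label{eqn_mu}
\langle v_i,P\rangle=\mu_{p,i}\,q_i+O(|q|^2),\qquad\mu_{p,i}>0,\quad i\in S(p).
\end{equation}

\begin{lemma}\label{lem_trans}
Let $y\in L$ lie in two charts, with coordinates $z$ and $z'$. The set $S(y)=\{i\mid z_i(y)=0\}$ is the same for both. For $i\in S(y)$ we have $z_i'=B_iz_i$ near $y$, where $B_i$ is a smooth matrix function and $B_i(y)=\mathrm{diag}(b,1/b)$ for some $b\neq0$.
\end{lemma}

\begin{proof}
Near $y$ the singular set of $P$ is the union of the transverse submanifolds $\{z_i=0\}$, $i\in S(y)$. At a generic point of the $i$th one, $\{u\mid\dd\langle u,P\rangle=0\}$ is a line, and it tends to $\R v_i$ as the point tends to $y$. So the submanifolds and their labels do not depend on the chart, and $z_i'=B_iz_i$. The field $\mathcal X_{\langle v_i,P\rangle}$ vanishes at $y$. By~\eqref{eqn_mu} it acts on the normal plane as a positive multiple of $\mathrm{diag}(1,-1)$ in both charts. Hence $B_i(y)$ is diagonal. Its determinant is $1$ because $\{x_i',\xi_i'\}=\{x_i,\xi_i\}$.
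\end{proof}

\subsection{Faces and corners}

An \emph{arm} in direction $i$ is one of the four half-axes of the plane $z_i$. It is \emph{outgoing} if it lies on the $x_i$-axis and \emph{incoming} otherwise. The \emph{sign} of a quadrant is the sign of $x_i\xi_i$ on it. Each arm bounds one quadrant of each sign. Let $\al_i^\pm$ be the involution sending an arm to the other arm of the adjacent quadrant of sign $\pm$. By Lemma~\ref{lem_trans} these notions are well defined at $y$ for $i\in S(y)$.

For $S\subset I$ consider the points $y\in L$ with $S(y)=S$, each equipped with an arm in every direction of $S$. They form a manifold on which $\Psi$ induces a locally free, locally transitive local action of
\[
V_S=\R^n/\mathrm{span}\{v_i\mid i\in S\}.
\]
A \emph{face of type $S$} is a component of this manifold. A \emph{corner} is a face of dimension zero, that is, a saddle $p$ with an arm in every direction of $S(p)$.

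If $S\subset S'$, a face of type $S'$ determines a face of type $S$, by moving slightly along the chosen arms in the directions of $S'\setminus S$. By Lemma~\ref{lem_trans} this does not depend on the chart, and it is compatible with composition. A corner $c$ at $p$ is a \emph{corner of} each face which it determines. Put $w_j(c)=v_j$ if the arm of $c$ in direction $j$ is incoming, and $w_j(c)=-v_j$ otherwise. The flow of $w_j(c)$ contracts that arm. Let $\sigma_S(c)\subset V_S$ be the closed cone spanned by the $w_j(c)$, $j\in S(p)\setminus S$.

By Lemma~\ref{lem_edge}, a one-dimensional face has exactly two corners, and their cones are opposite rays. For $j\in S(p)$ the \emph{edge move} $e_j$ sends $c$ to the other corner of its face of type $S(p)\setminus\{j\}$. For $l\neq j$ it preserves $w_l$ and commutes with $\al_l^\pm$. The direction $j$ may be replaced by another one. If $j\notin S$, then $c$ and $e_jc$ are corners of the same face of type $S$, and their cones lie on opposite sides of a common facet.

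\begin{lemma}\label{lem_fan}
Let $O$ be a face of type $S$.
\begin{enumerate}
\item[\textup{(a)}] The action of $V_S$ on $O$ is complete and simply transitive.
\item[\textup{(b)}] Any two corners of $O$ are joined by edge moves in directions outside $S$.
\item[\textup{(c)}] The cones of the corners of $O$, glued along the facets paired by edge moves, map homeomorphically onto $V_S$.
\end{enumerate}
Moreover, $L$ is compact.
\end{lemma}

\begin{proof}
Since $O$ is invariant under $\varphi^t$, it has a corner $c$. Consider the finitely many corners obtained from $c$ by edge moves in directions outside $S$. Their cones cover $V_S$, because a generic segment can leave one of them only by entering another.

One of these cones, with corner $c_0$, contains the image of $u_0$. The image lies in its interior because no $\lambda_j$ vanishes. Choose $y_0\in O$ close to $c_0$. For $u\in V_S$ and large $t$, the point $\varphi^{-t}(\Psi_{u+tu_0}y_0)$ is defined and independent of $t$. This is an injective equivariant map $V_S\to O$, so its image is open and closed. This proves (a), and shows that $\Psi$ is a global action on $L$.

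Now let $c'$ be any corner of $O$. Suppose that $u$ lies in the relative interior of the subcone of $\sigma_S(c')$ spanned by the $w_j(c')$, $j\in J$. For $y\in O$ near $c'$, and hence by (a) for all $y\in O$, the point $\Psi_{tu}y$ converges in $L$ as $t\to\infty$. Its limit, together with the arms along which it arrives, lies in the face of type $S\cup J$ determined by $c'$. Therefore
\begin{equation}\label{eqn_limit}
\text{$O$ and $u$ determine $J$ and this face.}
\end{equation}
Taking $u$ in the interior of $\sigma_S(c')$ shows that $c'$ is one of the corners found above, which is (b). If $u$ lies in the cones of two corners, then by~\eqref{eqn_limit} and (b) these corners are joined by edge moves in directions outside $S\cup J$. Such moves cross facets containing $u$. So the proper map in (c) is bijective.

Finally, fix $y\in O$. For each corner $c'$ of $O$ the set $\{\Psi_uy\mid u\in\sigma_S(c')\}$ is a translate under $\Psi$ of a relatively compact subset of a chart. So $O$ is relatively compact in $L$. There are finitely many faces, so $L$ is compact.
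\end{proof}

Faces are simply connected, so (a)--(c) also hold in $\wh L$. Let $\wh{\mathcal C}$ be the set of corners of $\wh L$. The group $\Ga$ acts on it freely, with finite quotient, and commutes with all the moves.

\subsection{Flat resolutions}

A \emph{pattern} is an element $\ep\in\{+,-,\bullet\}^I$. Put $S_\ep=\{i\mid\ep_i=\bullet\}$. On the corners in $\wh{\mathcal C}$ at saddles $p$ with $S_\ep\subset S(p)$, consider the moves
\[
\al_i^+,\ \al_i^-\quad(i\in S_\ep),\qquad\qquad\al_j^{\ep_j},\ e_j\quad(j\in S(p)\setminus S_\ep).
\]
They generate an equivalence relation, whose classes we call \emph{$\ep$-classes}. Informally, $\ep$ smooths each crossing $x_j\xi_j=0$ to the hyperbola of sign $\ep_j$. The result need not resemble any nearby fiber of $F$, but it is always flat.

\begin{lemma}\label{lem_flat}
The stabilizer in $\Ga$ of an $\ep$-class is virtually abelian.
\end{lemma}

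\begin{proof}
Write $S=S_\ep$ and choose lengths $\ell_j>0$ for $j\notin S$. To each orbit of the commuting involutions $\al_j^{\ep_j}$, $j\in S(p)\setminus S$, attach a copy of the parallelotope
\[
\Big\{\sum\nolimits_{j\in S(p)\setminus S}t_jv_j\ \Big|\ 0\leq t_j\leq\ell_j\Big\}\subset V_S .
\]
A corner $c$ in the orbit corresponds to the vertex with tangent cone $\sigma_S(c)$. Since $e_j$ commutes with $\al_l^{\ep_l}$ for $l\neq j$, the edge moves pair the facets. Glue paired facets by translations to get a complex $T_\ep$.

By Lemma~\ref{lem_fan}, a neighborhood of each vertex of $T_\ep$ is isometric to a neighborhood of $0$ in $V_S$. The local structure is constant along open cells, so $T_\ep$ is a manifold with a translation atlas. The group $\Ga$ acts cocompactly on it, so the constant vector fields are complete. Thus $V_S$ acts transitively on each component. An element of $\Ga$ preserving a component acts on it as a translation, and this action is faithful because $\Ga$ permutes the parallelotopes freely. So components have abelian stabilizers.

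The remaining moves $\al_i^\pm$, $i\in S$, generate a finite group commuting with the others. Hence an $\ep$-class consists of the corners of finitely many components.
\end{proof}

Now fix $S\subset I$ such that $(v_i)_{i\in S}$ is a basis, and fix signs $\ep_j$ for $j\notin S$. Let $\wh{\mathcal C}_S$ be the set of corners with $S(p)=S$. For $i\in S$ define $\al_i^\bullet\colon\wh{\mathcal C}_S\to\wh{\mathcal C}_S$ as follows. First apply $e_i$. As long as the current corner has directions $(S\setminus\{i\})\cup\{j\}$ with $j\neq i$, apply $\al_j^{\ep_j}$ and then $e_j$.

This process stops. Indeed, choosing any sign $\ep_i$, it alternates two involutions of the finite set of corners of $L$ whose directions contain $S\setminus\{i\}$, so it would eventually return to its starting point. Running it backwards shows that $\al_i^\bullet$ is an involution. It has an odd number of steps, each reversing the ray in $V_{S\setminus\{i\}}$. So $\al_i^\bullet$ reverses $w_i$, and it preserves $w_l$ for $l\neq i$.

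\begin{lemma}\label{lem_commute}
For distinct $i,l\in S$, each of $\al_i^+,\al_i^-,\al_i^\bullet$ commutes with each of $\al_l^+,\al_l^-,\al_l^\bullet$.
\end{lemma}

\begin{proof}
Only the pair $\al_i^\bullet,\al_l^\bullet$ needs an argument. Complete $(\ep_j)_{j\notin S}$ by arbitrary signs on $S$, and form the $n$-manifold $T_\ep$ with lengths $1$ on $S$ and $\ell$ outside $S$. Let $c'=(\al_i^\bullet\al_l^\bullet)^2c$. The corners $c$ and $c'$ have the same cone.

An edge move does not change the vertex of $T_\ep$ attached to a corner, and $\al_j^{\ep_j}$ with $j\notin S$ translates it by $\pm\ell v_j$. So the vertex of $c'$ is the translate of the vertex of $c$ by a vector of length $O(\ell)$. Since the cones agree, the same vector takes the center of the parallelotope of $c$ to the center of the parallelotope of $c'$. These parallelotopes have sides of length $1$, so for small $\ell$ they coincide. Hence $c'=c$.
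\end{proof}

\section{Simplicial volume near a saddle complex}\label{sec_local}

By Lemma~\ref{lem_fan}, $L_0$ is a compact semianalytic subset of $M$. So $L\to L_0$ extends to a $\Theta$-covering $X\to X_0$ of a neighborhood $X_0$ of $L_0$. After shrinking, $P$ is defined and equivariant on $X$, and for small $\varrho$ the sets $\{|P|\leq\varrho\}$ form a basis of compact neighborhoods of $L$. We pull the sets $M_k$ back to $X$. The goal of this section is the following.

\begin{prop}\label{prop_local}
For all small $\varrho>0$ there are, over $\{|P|\leq3\varrho\}$, a smooth map $G=(P,h)$ to $\R^n\times\R^I$ and a smooth equivariant map $\Phi_{\mathrm{in}}$ to $\A$ such that:
\begin{enumerate}
\item[\textup{(a)}] $\Theta$ preserves $\ker\dd G$, and each $M_k$ meets each fiber of $G$ in a relatively open set;
\item[\textup{(b)}] $0\neq\ker\dd G\subset\ker\dd\Phi_{\mathrm{in}}$ where $|P|\geq\varrho$;
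\item[\textup{(c)}] $|\int\Phi_{\mathrm{in}}^*\Om|$ is at most $8^n(2n)!$ times the number of saddles of $L$;
\item[\textup{(d)}] if $\int\Phi_{\mathrm{in}}^*\Om\neq0$, then $\Ga$ contains $n$ pairwise commuting non-amenable subgroups.
\end{enumerate}
\end{prop}

\subsection{An amenable cover}

Cover $L_0$ by the interiors of finitely many small closed balls, each lying in a chart and meeting $L_0$ only in the set $\{q=0\}$ of that chart. Arrange that each saddle $p$ lies in only one ball, whose chart is $D_p$. Lift the balls, and a subordinate partition of unity, to $X$. This gives balls $K_\nu$ with saddles $p_\nu$, coordinates $z^\nu$ and functions $\phi_\nu$. We shrink $X$ so that $\sum\phi_\nu=1$ on it. Put $|z_i^\nu|=1$ when $i\notin S(p_\nu)$, and define
\[
r_i=\sum\nolimits_\nu\phi_\nu\,|z_i^\nu|^2,\qquad i\in I.
\]
The group $\Theta$ permutes these functions. By Lemma~\ref{lem_trans} and compactness, after shrinking $X$ there is $C>1$ such that on $K_\nu\cap X$
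\begin{equation}\label{eqn_est}
C^{-1}r_i\leq|z_i^\nu|^2\leq Cr_i,\qquad|q|\leq C|P|,\qquad|\langle v_j,P\rangle-\mu_{p_\nu,j}\,q_j|\leq C|P|^2
\end{equation}
for $i\in I$ and $j\in S(p_\nu)$. In particular, if $r_i<1/C$ at a point of $K_\nu$, then $i\in S(p_\nu)$.

For a pattern $\ep$ and $0<\eta<1/2$, let $X_\ep\subset\{|P|<\eta\}$ be the open set of points which satisfy, for every $K_\nu$ containing them,
\begin{equation}\label{eqn_Xe}
S_\ep\subset S(p_\nu),\qquad|z_i|<\eta\ \ (i\in S_\ep),\qquad\ep_jx_j\xi_j>-\eta|z_j|^2\ \ (j\in S(p_\nu)\setminus S_\ep).
\end{equation}
The last condition gives $x_j+\ep_j\xi_j\neq0$, and the sign of this number selects a quadrant of sign $\ep_j$. So a point of $\wh X_\ep$ and a lifted ball containing it determine an $\ep$-class: take a corner at the center of the lifted chart whose arm in each direction $j\notin S_\ep$ bounds the selected quadrant.

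\begin{lemma}\label{lem_class}
For small $\eta$ this class does not depend on the ball.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eta\to0$. After translating by $\Ga$ and passing to a subsequence, they lie in two fixed lifted balls, select fixed quadrants, and converge to some $y\in\wh L$. Then $S_\ep\subset S(y)$.

For $j\in S(y)\setminus S_\ep$ we may assume that $z_j/|z_j|$ converges in both charts, and the limits lie in the closures of the selected quadrants. By Lemma~\ref{lem_trans}, $B_j(y)$ takes one of these quadrants to the other. So we may choose arms which correspond in the two charts in all directions of $S(y)$. In a direction $j\notin S(y)$ we may choose the arm containing $z_j(y)$. The two corners obtained are corners of one face through $y$. By Lemma~\ref{lem_fan}(b) they lie in the same $\ep$-class, a contradiction.
\end{proof}

Fix such an $\eta$. By Lemma~\ref{lem_flat} we can choose an equivariant map $\zeta_\ep$ from the set of $\ep$-classes to $Z$. We view it also as a locally constant map $\wh X_\ep\to Z$.

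\subsection{A generic arrangement}

We choose constants $K$, $(a_i)$, $R$, $\de$ in this order. Let $\mu=\min\mu_{p,i}$ and take $K>2C/(\eta\mu)$. There is $C_1$ such that, for small $\de$, we have $|P|\leq C_1\de$ on the polydiscs
\[
\Delta_p=\{|z_i|^2\leq3K\de\text{ for all }i\in S(p)\}\subset D_p .
\]
By~\eqref{eqn_est}, outside these polydiscs at most $n-1$ of the $r_i$ are at most $3K\de$.

Choose $a\in\R^I$ so that
\begin{equation}\label{eqn_generic}
\text{no $\tau\in\R^n$ satisfies $|\langle v_i,\tau\rangle-a_i|\leq C_1+1$ for $n+1$ indices $i$.}
\end{equation}
A large multiple of a generic vector has this property. When $(v_i)_{i\in S}$ is a basis, let $\tau_S$ be the solution of $\langle v_i,\tau_S\rangle=a_i$, $i\in S$. Put $b=\sum_\nu\phi_\nu\tau_{S(p_\nu)}$. Then $\langle v_i,b\rangle=a_i$ wherever $r_i<1/C$.

Choose $R>C_1$ so large that, for $|\tau|\geq R$, the vectors $v_i$ with $|\langle v_i,\tau\rangle|\leq1+\sup|\langle v_i,b\rangle-a_i|$ do not span $\R^n$. Finally let $\de$ be small and put $\varrho=2R\de$.

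Let $\psi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. On $\{|P|\leq3\varrho\}$ define
\[
\kappa=\chi\Big(\frac{|P|}{R\de}\Big),\qquad t_i=\Big\langle v_i,\frac P\de+\kappa b\Big\rangle-\kappa a_i,
\]
\[
m_i^\bullet=\chi\Big(\frac{r_i}{K\de}\Big),\qquad m_i^+=(1-m_i^\bullet)\,\psi(t_i),\qquad m_i^-=(1-m_i^\bullet)(1-\psi(t_i)).
\]

\begin{lemma}\label{lem_supp}
For small $\de$ the support of $m^\ep=\prod_im_i^{\ep_i}$ lies in $X_\ep$.
\end{lemma}

\begin{proof}
For $i\in S_\ep$ we have $r_i\leq2K\de$, which gives the first two conditions in~\eqref{eqn_Xe}. On the support of $m_j^{\ep_j}$, with $\ep_j=\pm$, we have $r_j\geq K\de$ and $\ep_jt_j\geq-1$. If $r_j\geq1/C$, then $|z_j|^2\geq C^{-2}$ while $q_j=O(\de)$, so the third condition holds. If $r_j<1/C$, then $t_j=\langle v_j,P\rangle/\de$. By~\eqref{eqn_est},
\[
\ep_jq_j\geq-2\de/\mu>-\eta K\de/C\geq-\eta|z_j|^2 .\qedhere
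\]
\end{proof}

Let $h_0\colon[0,\infty)\to\R$ be smooth, with $h_0'>0$ on $[0,3)$ and $h_0'=0$ on $[3,\infty)$. Define
\[
\Phi_{\mathrm{in}}=\sum\nolimits_\ep m^\ep\zeta_\ep,\qquad G=\Big(P,\big(h_0(r_i/(K\de))\big)_{i\in I}\Big).
\]

\begin{proof}[Proof of Proposition~\ref{prop_local}\textup{(a), (b)}]
The map $G$ is equivariant for a linear action of $\Theta$. On a fiber of $G$, both $P$ and the set $\{i\mid r_i=0\}$ are constant. So nearby points of a fiber are related by short flows of the symmetries $\mathcal X_{q_j}$, which preserve $M_k$. This proves (a).

Where $|P|\geq\varrho$, at most $n-1$ of the $r_i$ are at most $3K\de$, so $G$ has rank less than $2n$. There $\kappa=0$, so each $\dd m_i^\pm$ and $\dd m_i^\bullet$ vanishes on $\ker\dd G$. This proves (b).
\end{proof}

\begin{lemma}\label{lem_rank}
The form $\Phi_{\mathrm{in}}^*\Om$ vanishes outside the polydiscs $\Delta_p$.
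\end{lemma}

\begin{proof}
Locally $\Phi_{\mathrm{in}}$ is a polynomial in the functions $m_i^\bullet$ and $\psi(t_i)$. Outside the polydiscs at most $n-1$ of the $\dd m_i^\bullet$ are nonzero. So it suffices to show that the $\dd t_i$ with $|t_i|\leq1$ span a space of dimension at most $n$.

If $|P|\leq R\de$, then $\kappa=1$, and there are at most $n$ such indices by~\eqref{eqn_generic}. If $|P|\geq R\de$, the corresponding $v_i$ lie in a hyperplane, by the choice of $R$. These $t_i$ are then functions of $\kappa$ and of $n-1$ linear coordinates of $P/\de+\kappa b$.
\end{proof}

\subsection{Products of surfaces}

\begin{proof}[Proof of Proposition~\ref{prop_local}\textup{(c)}]
Let $p$ be a saddle and $S=S(p)$. On $\Delta_p$ we have $\kappa=1$ and $b=\tau_S$. For $j\notin S$ let $\ep_j$ be the sign of $\langle v_j,\tau_S\rangle-a_j$. By~\eqref{eqn_generic}, $m_j^{\ep_j}=1$ on $\Delta_p$. The key point is that \emph{these signs depend only on $S$, and not on $p$}. We use them to define the involutions $\al_i^\bullet$ of $\wh{\mathcal C}_S$.

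For $c\in\wh{\mathcal C}_S$ and $\beta\in\{+,-,\bullet\}^S$, let $\zeta(c,\beta)$ be the value of $\zeta_\ep$ on the class of $c$, where $\ep$ is $\beta$ extended by the signs $\ep_j$. The definitions of the moves show that
\begin{equation}\label{eqn_inv}
\zeta(\cdot,\beta)\text{ is invariant under }\al_i^+\text{ if }\beta_i\neq-,\quad\al_i^-\text{ if }\beta_i\neq+,\quad\al_i^\bullet\text{ if }\beta_i\neq\bullet .
\end{equation}
Let $T$ be the triangle with barycentric coordinates $(m^+,m^-,m^\bullet)$, oriented by $\dd m^+\wedge\dd m^-$. Define
\[
\Phi_c\colon T^S\to\A,\qquad\Phi_c=\sum\nolimits_\beta\Big(\prod\nolimits_{i\in S}m_i^{\beta_i}\Big)\zeta(c,\beta).
\]

Consider the map from $\Delta_p$ to the product of $n$ squares $\{|s|+|s'|\leq1\}$ with components
\[
\big(m_i^+\,\mathrm{sign}(x_i+\xi_i),\ \ m_i^-\,\mathrm{sign}(x_i-\xi_i)\big),\qquad i\in S.
\]
It is smooth by the proof of Lemma~\ref{lem_supp}, and it sends boundary to boundary. On the boundary it has positive scalar product with the orientation-preserving linear map $(x_i+\xi_i,x_i-\xi_i)_{i\in S}$. So it has degree one.

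The four triangles of each square correspond to the four arms, and the two signs agree exactly for the outgoing arms. Thus the $4^n$ products of triangles correspond to the corners at $p$. On a lift of $\Delta_p$, the map $\Phi_{\mathrm{in}}$ is this degree one map followed by the maps $\Phi_c$. Let $s(c)$ be $-1$ raised to the number of incoming arms of $c$. By Lemma~\ref{lem_rank},
\begin{equation}\label{eqn_sum}
\int\Phi_{\mathrm{in}}^*\Om=\sum_S\ \sum_{c\in\Ga\backslash\wh{\mathcal C}_S}s(c)\int_{T^S}\Phi_c^*\Om .
\end{equation}
The partial derivatives of $\Phi_c$ in the coordinates $m_i^\pm$ have $\ell^1$-norm at most $2$, and $T^S$ has volume $2^{-n}$. So each term is at most $2^n(2n)!$ in absolute value, which proves (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_local}\textup{(d)}]
Fix $S$, and let $\La_i$ be the group generated by $\al_i^+,\al_i^-,\al_i^\bullet$. By Lemma~\ref{lem_commute}, $\La=\prod_{i\in S}\La_i$ acts on $\wh{\mathcal C}_S$. Consider the part of~\eqref{eqn_sum} coming from one orbit $\mathcal O$ of $\Ga\times\La$, and fix $c\in\mathcal O$.

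For a subgroup $\La'\subset\La$ let $\Ga(\La')$ be the stabilizer of $\La'c$ in $\Ga$. The subgroup $\La_c=\{\lambda\in\La\mid\lambda c\in\Ga c\}$ has finite index. The equation $\lambda c=\gamma^{-1}c$ defines a homomorphism $\La_c\to\Ga$, which maps $\La'\cap\La_c$ onto $\Ga(\La')$. Hence the groups $\Ga(\La_i)$ commute pairwise. Moreover, for subgroups $\La_i'\subset\La_i$, the product of the $\Ga(\La_i')$ has finite index in $\Ga(\prod\La_i')$. It remains to show that $\mathcal O$ contributes zero if some $\Ga(\La_l)$ is amenable.

The contribution does not change if $\zeta$ is replaced on $\mathcal O$ by any other equivariant map satisfying~\eqref{eqn_inv}. To see this, apply Stokes' theorem to the linear homotopies between the two families $\Phi_c$. By~\eqref{eqn_inv}, the terms on the facets $m_i^-=0$, $m_i^+=0$ and $m_i^\bullet=0$ are matched by $\al_i^+$, $\al_i^-$ and $\al_i^\bullet$ respectively. They cancel, since each of these involutions reverses $s(c)$.

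Given $(\beta_i)_{i\neq l}$, let $\La_l'=\La_l$. For $i\neq l$ let $\La_i'$ be the dihedral group generated by the two involutions which~\eqref{eqn_inv} assigns to $\beta_i$. The groups $\Ga(\La_l)$ at different points of $\mathcal O$ are conjugate. So all orbits of $\prod\La_i'$ in $\mathcal O$ have amenable stabilizers in $\Ga$. We may therefore choose $\zeta(\cdot,\beta)$ constant on these orbits and independent of $\beta_l$. Then each $\Phi_c$ is independent of the $l$th triangle, and $\Phi_c^*\Om=0$.
\end{proof}

\section{Closed symplectic manifolds}\label{sec_closed}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The finitely many saddle complexes are compact and disjoint. Apply Proposition~\ref{prop_local} to each, with disjoint neighborhoods, and note that $|P|$ descends to $X_0$. A point of $M_0$ which is not a saddle is a non-real equilibrium. Around each such point choose a small coordinate ball, invariant under the circle of Lemma~\ref{lem_nf}(a) and disjoint from the other neighborhoods.

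We choose smooth functions $d_k\geq0$ with zero set $M_k$ so that they are circle invariant on these balls, and so that their lifts to each $X$ satisfy
\begin{equation}\label{eqn_dk}
\ker\dd G\subset\ker\dd d_k\qquad\text{on }\{|P|\leq2\varrho\}.
\end{equation}
By a partition of unity it is enough to do this separately near each of these sets. On the balls we average, since $M_k$ is invariant.

On $\{|P|\leq3\varrho\}$ let $x\notin M_k$. By Proposition~\ref{prop_local}(a), the part of the fiber of $G$ through $x$ which lies outside $M_k$ is compact. Choose disjoint open neighborhoods $N_1$ of this part and $N_2$ of $M_k$. Take a bump function at $G(x)$ whose support has preimage in $N_1\cup N_2$. Its composition with $G$ on $N_1$, extended by zero, is smooth, positive at $x$ and zero on $M_k$. Sum countably many such functions with rapidly decreasing positive coefficients, and average over $\Theta$. This gives~\eqref{eqn_dk}.

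Let $Q$ be the complement of much smaller open balls and of the sets $\{|P|<\varrho/2\}$. Let $\Phi_{\mathrm{out}}$ be given by Lemma~\ref{lem_collapse}. It has rank less than $2n$. Over each ball it is constant along the circle orbits. Interpolate it with a locally constant equivariant map, using an invariant cutoff. The result extends over the center and is still constant along the orbits, so it pulls $\Om$ back to zero. Using further cutoffs inside the sets $\{|P|<\varrho\}$, we get a smooth equivariant map $\Phi\colon\wh M\to\A$ with $\Phi^*\Om=0$ outside these sets.

Lift $\Phi$ to the covering $X$ attached to one saddle complex, and compare it with
\[
\Phi'=\chi(|P|/\varrho)\,\Phi_{\mathrm{in}}+\big(1-\chi(|P|/\varrho)\big)\,\Phi_{\mathrm{out}} .
\]
The two maps agree where $|P|\geq2\varrho$, so by Stokes' theorem they give the same integral. By~\eqref{eqn_dk} and Proposition~\ref{prop_local}(b), both $\Phi'$ and $\Phi_{\mathrm{in}}$ have rank less than $2n$ where $|P|\geq\varrho$. Therefore
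\[
\|M\|_\vartheta=\int_M\Phi^*\Om=\sum_{L_0}\frac1{|\Theta|}\int\Phi_{\mathrm{in}}^*\Om .
\]
Since $L$ has $|\Theta|$ times as many saddles as $L_0$, parts (c) and (d) of Proposition~\ref{prop_local} give (i) and (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_closed}]
In case (a) let $\vartheta$ be induced by the given map. Then $\|M\|_\vartheta>0$, because closed negatively curved manifolds have positive simplicial volume~\cite{Gr1}. Nontrivial elements of $\Ga$ have cyclic centralizers, so $\Ga$ has no two commuting non-amenable subgroups. Theorem~\ref{thm_main}(ii) gives the result.

In case (b) we have $\|M\|>0$ by~\cite{LS,Bu}. Suppose that such an integrable Hamiltonian exists. Passing to a finite cover, we may assume that $\Ga=\pi_1(M)$ is a lattice in the identity component of the isometry group of the universal cover. Let $\mathfrak g$ be its Lie algebra. Theorem~\ref{thm_main} gives commuting non-amenable subgroups $\Ga_1,\dots,\Ga_n$. Their Zariski closures are not amenable, so their Lie algebras contain commuting copies $\mathfrak s_i$ of $\mathfrak{sl}_2(\R)$.

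By~\cite{Mo} there is a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ extending one of $\mathfrak s=\bigoplus\mathfrak s_i$. Since $\dim(\mathfrak s\cap\mathfrak p)=2n=\dim\mathfrak p$ and $\mathfrak p$ generates $\mathfrak g$, we get $\mathfrak g=\mathfrak s$. So the group is $\mathrm{PSL}_2(\R)^n$. The subgroup $\Ga_i$ centralizes $\mathfrak s_j$ for $j\neq i$, so it lies in the $i$th factor. The projection of $\Ga$ to this factor normalizes the intersection of $\Ga$ with it, which is a non-elementary Fuchsian group. Hence the projection is discrete. Thus $\Ga$ has finite index in a product of Fuchsian groups, and $M$ is finitely covered by a product of surfaces.
\end{proof}

\begin{remark}
The hypothesis on equilibria was used only at the points of $M_0$ and at the point $p'$ in Lemma~\ref{lem_edge}. At all of these $\dd F=0$. So Theorem~\ref{thm_main} holds as soon as $H$ has no real resonant equilibrium among the points where $\dd F=0$. Replacing $H$ by a generic linear combination of the $f_i$, it therefore applies to every analytic system whose points of rank zero are non-degenerate, whatever its singularities of positive rank.
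\end{remark}

\begin{remark}\label{rem_open}
We do not know whether a compact quotient of the complex ball of dimension $n\geq2$ carries any analytic integrable system. Proposition~\ref{prop_strat} and Lemma~\ref{lem_collapse} localize its simplicial volume at finitely many points for every such system, and Theorem~\ref{thm_main} shows that real resonant equilibria would have to occur. At these the first integrals may involve invariant monomials other than the $q_i$. It would be interesting to decide whether the product structure of Section~\ref{sec_local} survives there.
\end{remark}

\end{document}
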